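\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{example}{Example}
\newcommand{\ho}{\mathring{h}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[An Optimal Conformally Invariant Sphere Theorem]
{An Optimal Conformally Invariant Differentiable Sphere Theorem for Submanifolds of Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed submanifold of dimension $n\ge3$ and arbitrary codimension immersed in a space form, and let $\ho$ be its traceless second fundamental form. We prove that if the conformal Laplacian minus $n(n-2)|\ho|^2$ is a positive operator, then $M$ is embedded and diffeomorphic to the standard sphere. The hypothesis is conformally invariant and the constant is optimal. In hyperbolic space this gives the best possible pinching function for closed submanifolds, which is strictly larger than that of Lei and Xu. The main step is a convergence theorem for a weighted mean curvature flow in dimensions $n\ge6$, in which the pointwise pinching of Andrews and Baker is replaced by the positivity of a single eigenvalue.
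\end{abstract}

\maketitle

\section{Introduction}

A sphere theorem for submanifolds recognizes the sphere from a bound on the second fundamental form. The method of stable currents, due to Lawson and Simons \cite{LS} and sharpened by Shiohama and Xu \cite{SX}, determines the topological type. To exclude exotic spheres one usually needs a curvature flow, as in Huisken's theorem on convex hypersurfaces \cite{Hu}.

Let $M^n$ be a connected submanifold immersed in the simply connected space form $\mathbb{F}^{n+q}(c)$ of curvature $c$. We write $h$ for its second fundamental form, $H=\tr h$ for its mean curvature vector, and $\ho$ for the traceless part of $h$. The basic convergence theorem in arbitrary codimension is due to Andrews and Baker \cite{AB}.

\begin{theorem}\label{AB}
Let $M^n$ $(n\ge4)$ be a closed submanifold of $\mathbb{R}^{n+q}$ with $H\ne0$ and $|h|^2\le\frac1{n-1}|H|^2$. Then the mean curvature flow contracts $M$ to a round point.
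\end{theorem}

Xu and Gu \cite{XG} obtained the corresponding sphere theorem from the Ricci flow. Liu, Xu, Ye and Zhao \cite{LXYZ} treated hyperbolic space under the condition $|h|^2\le\frac1{n-1}|H|^2+2c$. Put
\[
\alpha(n,|H|,c)=nc+\frac{n}{2(n-1)}|H|^2-\frac{n-2}{2(n-1)}\sqrt{|H|^4+4(n-1)c|H|^2}.
\]
Lei and Xu \cite{LX} improved the result of \cite{LXYZ} as follows.

\begin{theorem}\label{LX}
Let $M^n$ $(n\ge6)$ be a complete submanifold of $\mathbb{H}^{n+q}(c)$ with $\sup(|h|^2-\alpha(n,|H|,c))<0$ and $|H|^2+n^2c>0$. Then $M$ is compact, and the mean curvature flow contracts it to a round point. In particular $M$ is diffeomorphic to $\mathbb{S}^n$.
\end{theorem}

The example showing that $\alpha$ is sharp is a tube about a geodesic, which is not compact. This leaves open the question: \emph{what is the optimal differentiable sphere theorem for closed submanifolds of hyperbolic space?} There is also a more structural question. The three space forms are locally conformal to one another, and a M\"obius transformation does not change the smooth type of a submanifold. It does destroy the pinching conditions above. \emph{Is there a sharp conformally invariant condition behind these sphere theorems?} The model for such a statement is the theorem of Chang, Gursky and Yang \cite{CGY} on four-manifolds.

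We answer both questions. Consider the modified conformal Laplacian
\begin{equation}\label{L}
L=-\frac{4(n-1)}{n-2}\Delta+\scal-n(n-2)|\ho|^2
\end{equation}
on $M$; potentials of this kind, built from the Weyl tensor, were used by Gursky \cite{Gu}. We call a Schr\"odinger operator on a closed manifold \emph{positive} if its first eigenvalue is positive. The positivity of $L$ depends only on the conformal class of the ambient metric.

\begin{mthm}
Let $F:M^n\to N^{n+q}$ $(n\ge3)$ be an immersion of a closed connected manifold into a simply connected, locally conformally flat manifold. If $L$ is positive, then $F$ is an embedding and $M$ is diffeomorphic to the standard sphere $\mathbb{S}^n$. If moreover $n\ge6$ and $N=\mathbb{F}^{n+q}(c)$, then $F(M)$ is smoothly isotopic to a round sphere.
\end{mthm}

In $\mathbb{F}^{n+q}(c)$ the Gauss equation gives
\begin{equation}\label{pot}
\scal-n(n-2)|\ho|^2=(n-1)\big(|H|^2+nc-(n-1)|h|^2\big).
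\end{equation}
Hence we have the following consequence.

\begin{corollary}\label{hyp}
A closed submanifold $M^n$ $(n\ge3)$ immersed in $\mathbb{H}^{n+q}(c)$ with
\begin{equation}\label{new}
|h|^2<\frac{|H|^2+nc}{n-1}
\end{equation}
is embedded and diffeomorphic to $\mathbb{S}^n$.
\end{corollary}

With $y=|H|^2$, the right side of \eqref{new} exceeds $\alpha$ by
\[
\frac{n-2}{2(n-1)}\Big(\sqrt{y^2+4(n-1)cy}-(y+2nc)\Big).
\]
This is positive for $c<0$ and $y>-n^2c$, because $y^2+4(n-1)cy-(y+2nc)^2=-4c(y+n^2c)$. So Corollary \ref{hyp} strictly improves the sphere theorem in Theorem \ref{LX} at every value of $|H|$. No further improvement is possible.

\begin{example}
The product $\mathbb{S}^1(\rho)\times\mathbb{S}^{n-1}(r)\subset\mathbb{R}^{n+2}$ satisfies $|H|^2-(n-1)|h|^2=-(n-2)\rho^{-2}$. Letting $\rho\to\infty$ in \eqref{pot}, we see that $n(n-2)$ cannot be replaced by a smaller constant in the Main Theorem. Now regard $\mathbb{R}^{n+2}$ as a horosphere in $\mathbb{H}^{n+3}(c)$. The product lies in a totally geodesic $\mathbb{H}^{n+2}(c)$, where
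\[
|H|^2=\frac{(n-1)^2}{r^2}+\frac1{\rho^2}-n^2c,\qquad
|h|^2=\frac{|H|^2+nc}{n-1}+\frac{n-2}{(n-1)\rho^2}.
\]
Thus for $q\ge2$ the bound \eqref{new} cannot be raised at any single value $|H|>n\sqrt{-c}$.
\end{example}

H\"older's inequality gives an integral version of the Main Theorem.

\begin{corollary}
Let $M^n$ $(n\ge3)$ be a closed submanifold of $\mathbb{F}^{n+q}(c)$. If $n(n-2)\|\ho\|_{L^n}^2$ is less than the Yamabe constant of the induced metric, then $M$ is diffeomorphic to $\mathbb{S}^n$.
\end{corollary}

Unlike the hypothesis of Theorem \ref{LX}, inequality \eqref{new} does not imply positive Ricci curvature, and the mean curvature flow need not preserve it. For $n\ge5$, the tube about a totally geodesic $\mathbb{H}^2\subset\mathbb{H}^{n+1}$ has a negative Ricci eigenvalue. It satisfies \eqref{new} when its radius is large and violates it when its radius is small. We therefore pass conformally to Euclidean space and use a different flow. It evolves the immersion together with a positive weight $\chi$:
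\begin{equation}\label{flow}
\frac{\partial F}{\partial t}=\chi H,\qquad \frac{\partial\chi}{\partial t}=\chi\,\Delta\chi .
\end{equation}
For $\chi\equiv1$ this is the mean curvature flow. We say that $F_t$ \emph{converges to a round point} as $t\to T$ if it converges uniformly to a constant map, and every sequence $t_j\to T$ has a subsequence along which $F_{t_j}$ converges smoothly to a round sphere after translations, dilations and reparametrizations.

\begin{theorem}\label{conv}
Let $F_0:M^n\to\mathbb{R}^{n+q}$ $(n\ge6)$ be an immersion of a closed connected manifold. Suppose that for some $\theta\ge1$ the operator
\begin{equation}\label{Lth}
L_\theta=-\Delta+\theta\big(|H|^2-(n-1)|h|^2\big)
\end{equation}
is positive, and let $\varphi>0$ be its first eigenfunction. Then the solution of \eqref{flow} with initial data $F_0$ and $\chi_0=\varphi^{-1/(\theta(n-1))}$ exists on a finite maximal interval $[0,T)$. The operator $L_\theta$ remains positive, and $F_t$ converges to a round point as $t\to T$. In particular $M$ is diffeomorphic to $\mathbb{S}^n$.
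\end{theorem}

The hypothesis is weakest for $\theta=1$, and it is conformally invariant for $\theta=\frac{n-2}4$. It permits the potential to be negative on part of $M$, and it does not require $H\neq0$. In contrast, Theorems \ref{AB} and \ref{LX}, and the recent extensions of Theorem \ref{AB} by Chow \cite{Ch} and by Nguyen and Vogiatzi \cite{NV}, impose a condition at every point. Spectral hypotheses on the second fundamental form go back to Elworthy and Rosenberg \cite{ER}, who deduced from them the vanishing of homotopy and homology groups. Such conclusions do not detect the smooth structure.

The proof of Theorem \ref{conv} rests on the function
\[
U_K=a|H|^2-|h|^2+\frac{\Delta\chi}{\chi}-K|\nabla\log\chi|^2 .
\]
Adding such derivative terms is an idea familiar from Li--Yau \cite{LY} and Perelman \cite{Pe}. The evolution of $\Delta\chi$ contains a term $\langle H,h_{ij}\rangle\nabla_i\nabla_j\chi$ of no definite sign, and the weight in the first equation of \eqref{flow} cancels it exactly. The resulting differential inequality holds for all $K\ge n$ along the same flow. One value of $K$ gives the preservation of the pinching. Letting $K\to\infty$ shows that $\chi$ is constant on every blow-up limit, which is then a shrinking sphere by the work of Lynch and Nguyen \cite{LN}. Embeddedness follows from a second variation argument, which extends the Liouville theorem of Schoen and Yau \cite{SY} to arbitrary codimension. That argument also gives simple connectivity, from which we settle dimensions three, four and five.

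\section{Notations and formulas}

In Sections 2--5 the ambient space is $\mathbb{R}^{n+q}$ and $n\ge6$. We use orthonormal frames $\{e_i\}$ and $\{\nu_\alpha\}$ of the tangent and normal bundles, and sum over repeated Latin indices. Let $A_\alpha=\langle h,\nu_\alpha\rangle$, and put
\[
P_{ij}=\langle H,h_{ij}\rangle,\qquad B_{ij}=\langle h_{ik},h_{jk}\rangle,
\]
\[
R_1=\sum_{\alpha,\beta}\big(\langle A_\alpha,A_\beta\rangle^2+|[A_\alpha,A_\beta]|^2\big),\qquad R_2=|P|^2 .
\]
The Gauss equation gives $\Ric=P-B$, and Simons' identity reads
\begin{equation}\label{simons}
2\langle h,\nabla^2H\rangle+2\langle P,B\rangle=\Delta|h|^2-2|\nabla h|^2+2R_1 .
\end{equation}
By the Codazzi equation,
\begin{equation}\label{dec}
\nabla_kh_{ij}=S_{ijk}+\frac{\delta_{ij}\nabla_kH+\delta_{ik}\nabla_jH+\delta_{jk}\nabla_iH}{n+2},
\end{equation}
where $S$ is totally symmetric and traceless. Hence $|\nabla h|^2=|S|^2+\frac3{n+2}|\nabla H|^2$. Each eigenvalue of a traceless symmetric matrix $A$ has square at most $\frac{n-1}n|A|^2$. So, in every dimension,
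\begin{equation}\label{row}
\sum_j|\ho_{1j}|^2\le\frac{n-1}n|\ho|^2 .
\end{equation}

Fix a constant $a$ with
\begin{equation}\label{arange}
\frac{n+1}{n^2}\le a\le\frac1{n-1},
\end{equation}
and set
\[
b=na-1\in\Big(0,\frac1{n-1}\Big],\qquad \Psi=a|H|^2-|h|^2=\frac bn|H|^2-|\ho|^2,
\]
and $\Psi_\pm=\max\{\pm\Psi,0\}$. We need an estimate of the reaction terms that remains valid where $\Psi<0$.

\begin{lemma}\label{react}
We have $R_1-aR_2\le-|h|^2\Psi+\frac12\Psi_-^2$.
\end{lemma}

\begin{proof}
Choose the normal frame so that $H=|H|\nu_1$. Put $m=|H|^2/n$, $x=|\ho|^2$ and $y=\sum_{\alpha>1}|A_\alpha|^2$. Let $\mathring R_1$ be the expression $R_1$ formed from $\ho$. Then
\[
R_1=\mathring R_1+2m(x-y)+m^2,\qquad R_2=nm(x-y+m).
\]
The inequality of Li and Li \cite[Theorem 1]{LL} says that $\mathring R_1\le\frac32x^2$. It also bounds the terms with $\alpha,\beta>1$ by $\frac32y^2$. Diagonalizing $\mathring A_1$ shows that $\langle\mathring A_1,A_\alpha\rangle^2+|[\mathring A_1,A_\alpha]|^2\le2|\mathring A_1|^2|A_\alpha|^2$. So, as in \cite{AB,LX},
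\[
\mathring R_1\le(x-y)^2+4(x-y)y+\tfrac32y^2\le x^2+2xy .
\]
Thus $D=\mathring R_1-x^2$ satisfies $D\le\min\{x^2/2,\,2xy\}$. Since $b\le\frac15$,
\[
e:=R_1-aR_2+|h|^2\Psi=D-(1-b)my\le D-4bmy .
\]
There is nothing to prove if $e\le0$. If $e>0$, then $D>0$, $x>0$ and $e\le D(1-2bm/x)$. It follows that $x>2bm$, so $\Psi=bm-x<0$ and $e\le\frac12x(x-2bm)\le\frac12\Psi^2$.
\end{proof}

For a tangent vector $X$ and a constant $K$, put $Z=\langle h(X,e_j),\nabla_jH\rangle$ and
\begin{equation}\label{G}
\begin{split}
G={}&2|\nabla h|^2-2a|\nabla H|^2+8\langle h,\nabla_Xh\rangle-4a\langle H,\nabla_XH\rangle-2Z\\
&+2P(X,X)-2KB(X,X).
\end{split}
\end{equation}

\begin{lemma}\label{gradterms}
Let $K\ge n$ and $\Gamma=\frac{n-1}n(4K-n)+8$. Then
\[
G\ge\Big(\Gamma\Psi-\frac{8K-4n+14}{n^2}|H|^2\Big)|X|^2 .
\]
\end{lemma}

\begin{proof}
Take $X=|X|e_1$. Define normal-valued one-forms by $\eta_j=\frac1n\delta_{1j}H$ and $\xi_j=\ho_{1j}$. Then
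\[
Z=|X|\langle\eta+\xi,\nabla H\rangle,\qquad \langle H,\nabla_1H\rangle=n\langle\eta,\nabla H\rangle,
\]
\[
P_{11}=n\langle\eta,\eta+\xi\rangle,\qquad B_{11}=|\eta+\xi|^2,
\]
and \eqref{dec} gives
\[
\langle h,\nabla_1h\rangle=\langle\ho_{ij},S_{ij1}\rangle+\Big\langle\eta+\frac2{n+2}\xi,\nabla H\Big\rangle .
\]
Put $\sigma=1-2b$, $\rho=\frac{n-6}{n+2}$ and $d=\frac3{n+2}-a$. Since $n\ge6$, we have $0\le\rho\le\sigma\le1$ and $d\ge\frac1n$. The first line of \eqref{G} equals
\[
2|S|^2+8|X|\langle\ho_{ij},S_{ij1}\rangle+2d|\nabla H|^2+2|X|\langle\sigma\eta-\rho\xi,\nabla H\rangle .
\]
Completing the squares, we get $G\ge-(8|\ho|^2+I)|X|^2$, where
\[
I=\frac n2|\sigma\eta-\rho\xi|^2-2n\langle\eta,\eta+\xi\rangle+2K|\eta+\xi|^2 .
\]
The coefficient of $\langle\eta,\xi\rangle$ in $I$ is $4K-2n-n\sigma\rho>0$. Using $2\langle\eta,\xi\rangle\le|\eta|^2+|\xi|^2$ and $0\le\sigma-\rho\le\frac8{n+2}$, we obtain
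\begin{align*}
I&\le\Big(4K-3n+\frac n2\sigma(\sigma-\rho)\Big)|\eta|^2+\Big(4K-n-\frac n2\rho(\sigma-\rho)\Big)|\xi|^2\\
&\le(4K-3n+4)|\eta|^2+(4K-n)|\xi|^2 .
\end{align*}
By \eqref{row}, $8|\ho|^2+I\le(4K-3n+4)|H|^2/n^2+\Gamma|\ho|^2$. The lemma now follows from $|\ho|^2\le\frac{|H|^2}{n(n-1)}-\Psi$ and $\frac8{n(n-1)}\le\frac{10}{n^2}$.
\end{proof}

\section{Preservation of curvature pinching}

Since $H=\Delta F$, the system \eqref{flow} is $\partial_t(F,\chi)=\chi\Delta(F,\chi)$. By DeTurck's trick it is equivalent to the strictly parabolic quasilinear system
\[
\partial_t(F,\chi)=\chi g^{ij}\nabla^0_i\nabla^0_j(F,\chi),
\]
where $\nabla^0$ is the connection of the initial metric. So for closed $M$ and $\chi_0>0$ there is a unique smooth solution on a maximal interval $[0,T)$. The maximum principle gives
\begin{equation}\label{chibd}
\min\chi_0\le\chi\le\max\chi_0 ,
\end{equation}
and shows that the convex hull of $F_t(M)$ decreases in time. From $(\partial_t-\chi\Delta)|F|^2=-2n\chi$ we get $T<\infty$.

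We write
\[
X=\nabla\log\chi,\qquad E=\frac{\nabla^2\chi}\chi,\qquad w=\tr E,\qquad
\LL=\frac1\chi\frac\partial{\partial t}-\Delta-4\nabla_X .
\]
The quantities $Z$ and $G$ are formed with this $X$. Note that $\nabla X=E-X\otimes X$ and $\partial_t\chi=\chi^2w$.

\begin{lemma}\label{evo}
Along the flow \eqref{flow} we have
\begin{align*}
\textup{(i)}\quad&\LL|h|^2=-2|\nabla h|^2+2R_1+4Z-8\langle h,\nabla_Xh\rangle+2\langle P,E\rangle,\\
\textup{(ii)}\quad&\LL|H|^2=-2|\nabla H|^2+2R_2-4\langle H,\nabla_XH\rangle+2|H|^2w,\\
\textup{(iii)}\quad&\LL w=w^2+2w|X|^2+2\langle P,E\rangle+2Z+2P(X,X)-|H|^2|X|^2,\\
\textup{(iv)}\quad&\LL|X|^2=-2|E|^2+2|X|^4+2w|X|^2+2B(X,X).
\end{align*}
\end{lemma}

\begin{proof}
Under a normal variation with velocity $V$ one has $\partial_tg=-2\langle V,h\rangle$ and
\[
\partial_t|h|^2=2\langle h,\nabla^2V\rangle+2\langle V,h_{ij}\rangle B_{ij},\qquad
\partial_t|H|^2=2\langle H,\Delta V\rangle+2\langle V,h_{ij}\rangle P_{ij}.
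\]
For $V=\chi H$ we have
\[
\chi^{-1}\nabla_i\nabla_jV=\nabla_i\nabla_jH+X_i\nabla_jH+X_j\nabla_iH+E_{ij}H .
\]
Together with \eqref{simons}, this gives (i) and (ii).

Next, $\partial_tg=-2\chi P$, and the Codazzi equation gives $(\operatorname{div}P)(X)=Z+\frac12\nabla_X|H|^2$. The variation of the Laplacian is therefore
\begin{align*}
(\partial_t\Delta)\chi&=2\chi\langle P,\nabla^2\chi\rangle+\big\langle2\operatorname{div}(\chi P)-\nabla(\chi|H|^2),\nabla\chi\big\rangle\\
&=\chi^2\big(2\langle P,E\rangle+2Z+2P(X,X)-|H|^2|X|^2\big).
\end{align*}
Also
\[
\Delta(\partial_t\chi)=\Delta(\chi^2w)=\chi^2\big(\Delta w+4\nabla_Xw+2w^2+2w|X|^2\big).
\]
Since $\chi^{-1}\partial_tw=\chi^{-2}\partial_t(\Delta\chi)-w^2$, we obtain (iii).

Finally,
\[
\chi^{-1}\partial_t|X|^2=2P(X,X)+2\nabla_Xw+2w|X|^2,
\]
while Bochner's formula gives
\[
\Delta|X|^2=2|\nabla X|^2+2\nabla_X(w-|X|^2)+2(P-B)(X,X).
\]
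Now (iv) follows from $|E|^2=|\nabla X|^2+\nabla_X|X|^2+|X|^4$.
\end{proof}

For $K\ge n$ we define
\[
U_K=\Psi+w-K|X|^2 .
\]
Its relation to the spectral hypothesis is the identity
\begin{equation}\label{spec}
\big(-\Delta+(K-1)\Psi\big)\chi^{1-K}=(K-1)\,U_K\,\chi^{1-K}.
\end{equation}

\begin{proposition}\label{key}
Let $K\ge n$.

\textup{(i)} At every point where $-\frac12|X|^2\le U_K\le0$ we have $\LL U_K\ge|X|^4$.

\textup{(ii)} For each $t_1<T$ there is a constant $C$ such that $\LL U_K\ge-C|U_K|$ on $M\times[0,t_1]$.
\end{proposition}

\begin{proof}
When we combine the four equations of Lemma \ref{evo}, the terms $\langle P,E\rangle$ cancel:
\begin{align*}
\LL U_K={}&G-2(R_1-aR_2)+2a|H|^2w-|H|^2|X|^2\\
&+2K|E|^2+w^2-2(K-1)w|X|^2-2K|X|^4 .
\end{align*}
Since $K\ge n$, we have $2K|E|^2+w^2\ge3w^2$. Lemma \ref{react} and $|h|^2=a|H|^2-\Psi$ give
\[
-2(R_1-aR_2)\ge2a|H|^2\Psi-3\Psi^2+\Psi_+^2 .
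\]
With Lemma \ref{gradterms} and $\Psi+w=U_K+K|X|^2$, we arrive at
\begin{equation}\label{LU}
\LL U_K\ge\Phi\big(U_K+K|X|^2\big),
\end{equation}
where $\Phi$ is the quadratic polynomial
\begin{align*}
\Phi(s)={}&2a|H|^2s-\Big(1+\frac{8K-4n+14}{n^2}\Big)|H|^2|X|^2+\Gamma\Psi|X|^2\\
&+3s(s-2\Psi)+\Psi_+^2-2(K-1)(s-\Psi)|X|^2-2K|X|^4 .
\end{align*}
Let $K-\frac12\le\mu\le K$. Then
\[
\Phi(\mu|X|^2)=c_1|H|^2|X|^2+c_2|X|^4-c_3\Psi|X|^2+\Psi_+^2,
\]
with
\begin{align*}
c_1&=2a\mu-1-\frac{8K-4n+14}{n^2},\\
c_2&=\mu(3\mu-2K+2)-2K,\\
c_3&=6(\mu-K)+n+\frac{4K}n-7 .
\end{align*}
By \eqref{arange} and $K\ge n\ge6$,
\[
n^2c_1\ge(2n-6)K-n^2+3n-15\ge n^2-3n-15>0 .
\]
Moreover $c_2\ge K^2-2K-\frac14$ and $0\le n-6\le c_3\le K$. Hence $\Psi_+^2-c_3\Psi|X|^2\ge-\frac14K^2|X|^4$, and
\begin{equation}\label{Phi}
\Phi(\mu|X|^2)\ge\Big(\frac34K^2-2K-\frac14\Big)|X|^4\ge|X|^4 .
\end{equation}
Assertion (i) follows from \eqref{LU} and \eqref{Phi}. On $M\times[0,t_1]$, the function $U_K$, the vector $X$ and the coefficients of $\Phi$ are bounded. So $\Phi(U_K+K|X|^2)\ge\Phi(K|X|^2)-C|U_K|$, which gives (ii).
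\end{proof}

Until the end of Section 5, we take the initial data of Theorem \ref{conv} and put $K_0=1+\theta(n-1)\ge n$. Then $\chi_0^{1-K_0}=\varphi$. By \eqref{spec}, $U_{K_0}>0$ at $t=0$ when $a=\frac1{n-1}$. As $M$ is compact, we can fix
\[
a\in\Big[\frac{n+1}{n^2},\frac1{n-1}\Big)
\]
so that $U_{K_0}>0$ still holds at $t=0$.

\begin{theorem}\label{pres}
We have $U_{K_0}>0$ on $M\times[0,T)$. In particular, $L_\theta$ is positive for all $t\in[0,T)$.
\end{theorem}

\begin{proof}
By Proposition \ref{key}(ii), \eqref{chibd} and the maximum principle, for each $t_1<T$ there is $C'$ such that $U_{K_0}\ge e^{-C't}\min_MU_{K_0}(\cdot,0)$ on $M\times[0,t_1]$. Then \eqref{spec} gives $L_\theta\chi^{1-K_0}>0$. Integrating this against the first eigenfunction of $L_\theta$ shows that the first eigenvalue is positive.
\end{proof}

\section{A gradient estimate}

The flow does not depend on $K$, so Proposition \ref{key} can be applied with larger and larger $K$. This shows that the gradient of the weight is negligible near a singularity.

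\begin{theorem}\label{grad}
For every $K\ge K_0$ there is a constant $C_K>0$ such that
\[
K|\nabla\log\chi|^2\le\Psi+w+C_K\qquad\text{on }M\times[0,T).
\]
\end{theorem}

\begin{proof}
The claim is that $U_K\ge-C_K$. It holds for $K_0$ by Theorem \ref{pres}. Since $U_K$ is nonincreasing in $K$, it suffices to pass from $K$ to $K'=K+\frac14$. Put
\[
C_{K'}=\max\big\{2C_K,\,-\min_MU_{K'}(\cdot,0)\big\}.
\]
Suppose that the minimum of $U_{K'}$ over some $M\times[0,t_1]$ is less than $-C_{K'}$. It is attained at a positive time, so $\LL U_{K'}\le0$ at the minimum point. At the same point,
\[
\tfrac14|X|^2=U_K-U_{K'}\ge-C_K-U_{K'}>-\tfrac12U_{K'}>0 .
\]
Proposition \ref{key}(i) then gives $\LL U_{K'}\ge|X|^4>0$, a contradiction.
\end{proof}

\section{Convergence}

Set
\[
Q=|h|^2+|X|^2+|E| .
\]
The flow is invariant under the scaling $(F,\chi,t)\mapsto(\lambda F,\chi,\lambda^2t)$, which multiplies $Q$ and $U_K$ by $\lambda^{-2}$.

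\begin{lemma}\label{reg}
Consider a solution of \eqref{flow} on $M\times[-1,0]$, with $M$ closed, $Q\le1$ and $\Lambda^{-1}\le\chi\le\Lambda$. Then for each $k$, $|\nabla^kh|+|\nabla^k\chi|\le C(n,q,k,\Lambda)$ at time $0$.
\end{lemma}

\begin{proof}
The quantities $|h|$, $|\partial_tF|$ and $|\partial_tg|$ are bounded. By interpolation, the tangent plane at a fixed point of $M$ turns by at most $C|t-t'|^{1/2}$ between times $t$ and $t'$. So near any $(x,0)$ the solution is the graph of a map $f$ over a backward parabolic cylinder of uniform size in the tangent plane. The components of $F$ and the function $\chi$ are all annihilated by $\partial_t-\chi\Delta$. Hence, in graph coordinates,
\[
\partial_tf=\chi\,g^{ij}(Df)\,D_{ij}f,\qquad \partial_t\chi=\chi\,g^{ij}(Df)\,D_{ij}\chi .
\]
The spatial $C^2$ norms of $f$ and $\chi$ are bounded because $Q\le1$, and so their time derivatives are bounded. By interpolation, the coefficients $\chi g^{ij}(Df)$ are bounded in a parabolic H\"older norm. They are uniformly elliptic, and each component of $(f,\chi)$ solves the same scalar equation. The interior Schauder estimates, applied repeatedly, bound all higher derivatives.
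\end{proof}

If $Q$ were bounded on $M\times[0,T)$, then by Lemma \ref{reg} the pair $(F_t,\chi_t)$ would converge smoothly as $t\to T$ to an immersion and a positive function, and the flow could be continued. So $Q$ is unbounded.

We shall use the following results of Lynch and Nguyen \cite[Corollary 3.3 and Theorem 1.1]{LN}. The first rests on a theorem of Ni and Wu \cite{NW}. The blow-up argument below is modeled on the proof of Theorem \ref{AB} given in \cite{LN}.

\begin{theorem}[\textbf{Lynch--Nguyen}]\label{LN}
Let $n\ge4$ and $a<\frac1{n-1}$.

\textup{(i)} A complete $n$-dimensional immersed submanifold of $\mathbb{R}^{n+q}$ with bounded, nowhere vanishing $H$ and with $|h|^2\le a|H|^2$ is compact.

\textup{(ii)} A compact ancient $n$-dimensional mean curvature flow in $\mathbb{R}^{n+q}$ with $H\neq0$ and $|h|^2\le a|H|^2$ everywhere is a family of shrinking round spheres.
\end{theorem}

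\begin{proof}[Proof of Theorem \ref{conv}]
Let $t_j\to T$, and choose $(x_j,s_j)\in M\times[0,t_j]$ with
\[
Q_j:=\max_{M\times[0,t_j]}Q=Q(x_j,s_j).
\]
Then $Q_j\to\infty$ and $s_j\to T$. Put $t_j'=\min\{t_j,\,s_j+Q_j^{-1}\}$ and $\tau_j=Q_j(t_j'-s_j)\in[0,1]$. For $t\in[-Q_jt_j',0]$ define
\[
F_j(\cdot,t)=\sqrt{Q_j}\,\big(F(\cdot,t_j'+t/Q_j)-F(x_j,t_j')\big),\qquad
\chi_j(\cdot,t)=\chi(\cdot,t_j'+t/Q_j).
\]
These solutions satisfy $Q\le1$ and \eqref{chibd}. By Lemma \ref{reg} and the standard compactness theorem for pointed immersions, a subsequence converges locally smoothly to a solution on $M_\infty\times(-\infty,0]$, where $M_\infty$ is connected and the time slices are complete. We may assume that $\tau_j\to\tau$. The limit satisfies $Q\le1$ and $Q(x_\infty,-\tau)=1$.

By Theorem \ref{grad}, $U_K\ge-C_K/Q_j$ on the $j$-th solution. So on the limit $U_K\ge0$ for every $K\ge K_0$, which forces $X\equiv0$. Thus $\chi$ is constant in space, and by \eqref{flow} also in time. Up to a constant change of time scale, the limit is an ancient mean curvature flow. It satisfies $Q=|h|^2$, and $U_K\ge0$ now says that $|h|^2\le a|H|^2$.

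On the limit, the function
\[
\Psi_1=\frac{|H|^2}{n-1}-|h|^2\ge\Big(\frac1{n-1}-a\Big)|H|^2
\]
is nonnegative and vanishes exactly where $H$ does. By Lemma \ref{evo}, \eqref{dec}, and Lemma \ref{react} with the constant $\frac1{n-1}$, it satisfies $\LL\Psi_1\ge0$. It is positive near $(x_\infty,-\tau)$. The strong maximum principle then gives $H\ne0$ everywhere at time $0$, and $M_\infty$ is compact by Theorem \ref{LN}(i). A compact submanifold of Euclidean space is not minimal, so the strong maximum principle gives $H\neq0$ at all times. By Theorem \ref{LN}(ii) the limit is a shrinking round sphere.

On a shrinking sphere $|h|^2$ is strictly increasing. Since $Q\le1=Q(x_\infty,-\tau)$, we get $\tau=0$. Hence $t_j'=t_j$ for large $j$. Because $M_\infty$ is compact and $M$ is connected, the convergence is global. So $M$ is diffeomorphic to $\mathbb{S}^n$, and the rescalings of $F_{t_j}$ converge along the subsequence to a round sphere. In particular the diameter of $F_{t_j}(M)$ tends to zero along it. As the convex hulls decrease, $F_t$ converges uniformly to a point. Together with Theorem \ref{pres}, this proves the theorem.
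\end{proof}

\section{The sphere theorem}

From now on $n\ge3$. Let $F:M\to N$ be as in the Main Theorem, with induced metric $g$. For a metric $\hat g=e^{2u}g$ on $M$ we set $|\ho|^2_{\hat g}=e^{-2u}|\ho|^2$ and
\[
\mathcal R(\hat g)=\scal_{\hat g}-n(n-2)|\ho|_{\hat g}^2 .
\]
The normal-valued tensor $\ho$ is unchanged by a conformal change of the ambient metric. So $\mathcal R(\hat g)$ depends only on $\hat g$, $F$ and the conformal class of $N$. For $\varphi>0$, the transformation law of scalar curvature gives
\[
\mathcal R\big(\varphi^{4/(n-2)}g\big)=\varphi^{-\frac{n+2}{n-2}}L\varphi .
\]
Therefore $L$ is positive if and only if $\mathcal R(\hat g)>0$ for some $\hat g$ conformal to $g$.

By Kuiper \cite{Ku}, $N$ admits a conformal immersion into $\mathbb{S}^{n+q}$. The image of $M$ misses a point, from which we project stereographically. This gives an immersion of $M$ into $\mathbb{R}^{n+q}$ for which $L$ is positive. If that immersion is injective, then so is $F$. We may therefore work in Euclidean space, where \eqref{pot} gives
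\begin{equation}\label{LLth}
L=\frac{4(n-1)}{n-2}\,L_\theta,\qquad\theta=\frac{n-2}4 .
\end{equation}

We first prove injectivity. In codimension zero the next theorem is the case of positive scalar curvature of the Schoen--Yau Liouville theorem \cite{SY}; see also \cite{CL,LUY}. The inequality \eqref{sturm} in its proof is a form of the injectivity criterion for curves in terms of Ahlfors' Schwarzian derivative, due to Chuaqui and Gevirtz \cite{CG}. Stowe \cite{St} developed such criteria for conformal immersions. We combine it with the second variation of length.

\begin{theorem}\label{inj}
Let $F:M^n\to\mathbb{R}^{n+q}$ $(n\ge3)$ be an immersion of a connected manifold. If there is a complete metric $\hat g=e^{2u}g$ with $\mathcal R(\hat g)>0$, then $F$ is injective and $M$ is simply connected.
\end{theorem}

\begin{proof}
Give $\mathbb{R}\times\mathbb{R}^{n+q}\times\mathbb{R}$ the Lorentzian product
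\[
\langle(r,x,s),(r',x',s')\rangle=x\cdot x'-rs'-r's,
\]
and put $Y=e^u(1,F,\frac12|F|^2)$. Then $\langle Y,Y\rangle=0$, $\langle dY,dY\rangle=\hat g$, and
\begin{equation}\label{chord}
-\langle Y(x),Y(y)\rangle=\tfrac12e^{u(x)+u(y)}|F(x)-F(y)|^2 .
\end{equation}
Write the second fundamental form of $Y$ as $\hat\nabla^2Y=\beta+\hat g\,\zeta$, with $\beta$ traceless. Modulo $Y$ and the image of $dY$, the tensor $\hat\nabla^2Y$ equals $e^u(0,h,h\cdot F+g)$. Both $\beta$ and $(0,\ho,\ho\cdot F)$ are orthogonal to the image of $dY$, and therefore
\[
\beta\equiv e^u(0,\ho,\ho\cdot F)\pmod Y .
\]
The right side is orthogonal to the null vector $Y$. So in a $\hat g$-orthonormal frame the products $\langle\beta_{ij},\beta_{kl}\rangle$ are those of a traceless symmetric form with values in a Euclidean space, of squared norm $|\ho|^2_{\hat g}$.

The Gauss equation for $Y$ gives
\begin{align*}
\scal_{\hat g}&=n(n-1)\langle\zeta,\zeta\rangle-|\ho|_{\hat g}^2,\\
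\Ric_{\hat g}(e_1,e_1)&=(n-1)\langle\zeta,\zeta\rangle+(n-2)\langle\zeta,\beta_{11}\rangle-\sum_j|\beta_{1j}|^2 .
\end{align*}
Put $p(e_1)=\langle\zeta+\beta_{11},\zeta+\beta_{11}\rangle$. Using \eqref{row}, we obtain
\begin{equation}\label{ricp}
\begin{split}
\Ric_{\hat g}(e_1,e_1)-\frac{n-2}2\,p(e_1)
&=\frac n2\langle\zeta,\zeta\rangle-\sum_j|\beta_{1j}|^2-\frac{n-2}2|\beta_{11}|^2\\
&\ge\frac n2\langle\zeta,\zeta\rangle-\frac{n-1}2|\ho|_{\hat g}^2=\frac{\mathcal R(\hat g)}{2(n-1)}>0 .
\end{split}
\end{equation}

Suppose that two distinct points have the same image under $F$, and join them by a minimizing unit speed geodesic $\gamma$ of $\hat g$. Write $Y(s)=Y(\gamma(s))$ and $f(s)=-\langle Y(s),Y(0)\rangle\ge0$. By \eqref{chord}, the zeros of $f$ have order exactly two. Let $l$ be the first positive zero. Then $\psi=\sqrt f$ is smooth on $[0,l]$, positive in the interior and zero at both ends.

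Along $\gamma$ we have
\[
\langle Y,Y'\rangle=\langle Y',Y''\rangle=0,\qquad\langle Y',Y'\rangle=-\langle Y,Y''\rangle=1,\qquad\langle Y'',Y''\rangle=p,
\]
where $p=p(\gamma')$. The vector $W=Y(0)+f'Y'-fY''$ is orthogonal to the nonzero null vector $Y$, so it is not timelike. Thus on $(0,l)$,
\begin{equation}\label{sturm}
0\le\langle W,W\rangle=2ff''-f'^2+pf^2=\psi^3(4\psi''+p\psi).
\end{equation}
Integration by parts gives $\int_0^lp\psi^2\ge4\int_0^l\psi'^2$. Since $\gamma$ is minimizing, the second variation formula gives $\int_0^l\Ric_{\hat g}(\gamma',\gamma')\psi^2\le(n-1)\int_0^l\psi'^2$. By \eqref{ricp},
\[
0<\int_0^l\Big(\Ric_{\hat g}(\gamma',\gamma')-\frac{n-2}2\,p\Big)\psi^2\le(3-n)\int_0^l\psi'^2\le0 .
\]
This contradiction shows that $F$ is injective. The same argument applies to the induced immersion of the universal cover of $M$, so the covering is trivial.
\end{proof}

The next two lemmas deal with dimensions four and five.

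\begin{lemma}\label{four}
If $n=4$ and $\mathcal R(\hat g)>0$, then $\hat g$ has positive isotropic curvature.
\end{lemma}

\begin{proof}
By the Gauss equation for $Y$, the curvature tensor of $\hat g$ is the sum of $\langle\beta_{ik},\beta_{jl}\rangle-\langle\beta_{il},\beta_{jk}\rangle$ and a tensor with zero Weyl part and scalar curvature $\scal_{\hat g}+|\ho|_{\hat g}^2$. In dimension four, the second summand contributes one third of its scalar curvature to
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.
\]
Each component $A$ of $\beta$ is a traceless symmetric matrix, and contributes
\[
-(A_{11}+A_{22})^2-(A_{13}+A_{24})^2-(A_{14}-A_{23})^2\ge-|A|^2 .
\]
The total is at least $\frac13(\scal_{\hat g}-2|\ho|_{\hat g}^2)\ge\frac13\mathcal R(\hat g)>0$.
\end{proof}

The following is a weighted Lawson--Simons argument, in the spirit of \cite{ER}.

\begin{lemma}\label{five}
If $n=5$, $M$ is closed and $\mathcal R(e^{2u}g)>0$, then $H_2(M;\mathbb{Z})=0$.
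\end{lemma}

\begin{proof}
In terms of the metric $g$ induced from Euclidean space, the hypothesis reads
\begin{equation}\label{u5}
\Delta u+\tfrac32|\nabla u|^2<\tfrac1{10}|H|^2-2|\ho|^2 .
\end{equation}
Suppose that $H_2(M;\mathbb{Z})\ne0$. By Federer and Fleming \cite{FF}, applied to the metric $e^ug$, there is a nonzero integral $2$-cycle $\Sigma$ which minimizes $\int e^u\,d\|\Sigma\|$ in its homology class.

Let $V_A$ be the gradients of the coordinate functions of $F$. Let $J_A(t)$ be the Jacobian of the flow of $V_A$ on a tangent plane spanned by $e_1,e_2$. The tensor $\nabla V_A$ is the shape operator in the direction of the normal part of the $A$-th coordinate vector. Hence
\[
\sum_AV_A\otimes V_A=g,\qquad\sum_A\nabla_{V_A}V_A=0,\qquad\sum_AJ_A'(0)V_A=0 .
\]
The trace formula of Lawson and Simons \cite{LS}, in its Euclidean form \cite{Xi}, is
\[
\sum_AJ_A''(0)=\Theta:=\sum_{i\le2<j}\big(2|h_{ij}|^2-\langle h_{ii},h_{jj}\rangle\big).
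\]
Summing the second variations of the weighted mass along these flows, we get
\begin{equation}\label{stab}
0\le\int\big(\Theta+\Delta u+|\nabla u|^2\big)e^u\,d\|\Sigma\| .
\end{equation}
Put $z=\ho_{11}+\ho_{22}$ and $m=2\sum_{i\le2<j}|h_{ij}|^2$. Then
\[
\Theta=m+|z|^2-\tfrac15\langle H,z\rangle-\tfrac6{25}|H|^2,\qquad|\ho|^2\ge m+\tfrac56|z|^2 .
\]
By \eqref{u5},
\[
\Theta+\Delta u+|\nabla u|^2<-m-\tfrac23|z|^2-\tfrac15\langle H,z\rangle-\tfrac7{50}|H|^2\le0,
\]
which contradicts \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Main Theorem]
As explained above, we may take $N=\mathbb{R}^{n+q}$, and there is a conformal metric $\hat g$ with $\mathcal R(\hat g)>0$. By Theorem \ref{inj}, $F$ is an embedding and $M$ is simply connected.

If $n=3$, then $M$ is diffeomorphic to $\mathbb{S}^3$ by Perelman's solution of the Poincar\'e conjecture (see \cite{MT}). If $n=4$, we use Lemma \ref{four}: a closed simply connected four-manifold with positive isotropic curvature is diffeomorphic to $\mathbb{S}^4$ \cite{Ha,CZ}. If $n=5$, we use Lemma \ref{five}: a closed simply connected five-manifold with $H_2=0$ is diffeomorphic to $\mathbb{S}^5$ \cite{Sm}.

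Let $n\ge6$. Then $\theta=\frac{n-2}4\ge1$, so by \eqref{LLth} Theorem \ref{conv} applies and $M$ is diffeomorphic to $\mathbb{S}^n$. Moreover $L$ stays positive along the flow, so every $F_t$ is an embedding by Theorem \ref{inj}. For $t$ close to $T$, a rescaling of $F_t(M)$ is smoothly close to a round sphere, and hence isotopic to it. This gives the required isotopy in $\mathbb{R}^{n+q}$, and by stereographic projection in $\mathbb{S}^{n+q}$. For $\mathbb{H}^{n+q}(c)$ we use the ball model. The flow remains in the convex hull of $F(M)$, and therefore in a compact subset of the ball.
\end{proof}

\section{Final Remarks}

The Example shows that the coefficient $n-1$ in \eqref{Lth} is optimal. We do not know the least admissible $\theta$ in Theorem \ref{conv}, but it is at least $\frac{n-2}{2(n-1)}$. To see this, let $0<\kappa=\theta(n-1)<\frac{n-2}2$. Take the hypersurface of revolution with metric $ds^2+r(s)^2g_{\mathbb{S}^{n-1}}$, where $r=\varepsilon(2+\cos s)$. Bend its axis, in one extra dimension, into a circle of radius $\rho$ whose length is a multiple of the period. This gives an embedding of $\mathbb{S}^1\times\mathbb{S}^{n-1}$ in $\mathbb{R}^{n+2}$ with the same local metric, and
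\[
r^{2\kappa}L_\theta\,r^{-2\kappa}=2\kappa(n-2-2\kappa)\frac{\sin^2s}{(2+\cos s)^2}+O(\varepsilon^2+\rho^{-2}).
\]
The first eigenfunction is a $2\pi$-periodic function of $s$, and on such functions $\Delta$ does not depend on $\varepsilon$ or $\rho$. The leading term on the right is nonnegative and not identically zero. Hence $L_\theta$ is positive for small $\varepsilon$ and large $\rho$.

Our convergence statement concerns the weighted flow \eqref{flow}. We make no claim that the unweighted mean curvature flow converges under \eqref{new}. In the sphere, the conjecture of Liu, Xu, Ye and Zhao recorded in \cite[Conjecture B]{LX} asks for convergence under $|h|^2<\alpha(n,|H|,c)$. That condition does not imply the positivity of $L_\theta$ for small $|H|$ by any pointwise comparison, and the conjecture is not settled here.

\begin{thebibliography}{99}

\bibitem{AB} B. Andrews and C. Baker, Mean curvature flow of pinched submanifolds to spheres, J. Differential Geom. 85 (2010), 357--395.

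\bibitem{CGY} S.-Y. A. Chang, M. Gursky and P. Yang, A conformally invariant sphere theorem in four dimensions, Publ. Math. IH\'ES 98 (2003), 105--143.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, Ricci flow with surgery on four-manifolds with positive isotropic curvature, J. Differential Geom. 74 (2006), 177--264.

\bibitem{CL} O. Chodosh and C. Li, Generalized soap bubbles and the topology of manifolds with positive scalar curvature, Ann. of Math. 199 (2024), 707--740.

\bibitem{Ch} T.-K. A. Chow, Tensorial pinching by deforming curvature cones in higher codimension mean curvature flow, arXiv:2610.25610.

\bibitem{CG} M. Chuaqui and J. Gevirtz, Simple curves in $\mathbb{R}^n$ and Ahlfors' Schwarzian derivative, Proc. Amer. Math. Soc. 132 (2004), 223--230.

\bibitem{ER} K. D. Elworthy and S. Rosenberg, Homotopy and homology vanishing theorems and the stability of stochastic flows, Geom. Funct. Anal. 6 (1996), 51--78.

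\bibitem{FF} H. Federer and W. Fleming, Normal and integral currents, Ann. of Math. 72 (1960), 458--520.

\bibitem{Gu} M. Gursky, Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere, Math. Ann. 318 (2000), 417--431.

\bibitem{Ha} R. Hamilton, Four-manifolds with positive isotropic curvature, Comm. Anal. Geom. 5 (1997), 1--92.

\bibitem{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, J. Differential Geom. 20 (1984), 237--266.

\bibitem{Ku} N. H. Kuiper, On conformally-flat spaces in the large, Ann. of Math. 50 (1949), 916--924.

\bibitem{LS} H. B. Lawson and J. Simons, On stable currents and their application to global problems in real and complex geometry, Ann. of Math. 98 (1973), 427--450.

\bibitem{LX} L. Lei and H. W. Xu, An optimal convergence theorem for mean curvature flow of arbitrary codimension in hyperbolic spaces, arXiv preprint, 2015.

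\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, The positive mass theorem with arbitrary ends, J. Differential Geom. 128 (2024), 257--293.

\bibitem{LL} A.-M. Li and J. Li, An intrinsic rigidity theorem for minimal submanifolds in a sphere, Arch. Math. 58 (1992), 582--594.

\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153--201.

\bibitem{LXYZ} K. F. Liu, H. W. Xu, F. Ye and E. T. Zhao, Mean curvature flow of higher codimension in hyperbolic spaces, Comm. Anal. Geom. 21 (2013), 651--669.

\bibitem{LN} S. Lynch and H. T. Nguyen, Pinched ancient solutions to the high codimension mean curvature flow, Calc. Var. Partial Differential Equations 60 (2021). Numbering as in arXiv:1709.09697.

\bibitem{MT} J. Morgan and G. Tian, Ricci Flow and the Poincar\'e Conjecture, Clay Math. Monographs 3, Amer. Math. Soc., 2007.

\bibitem{NV} H. T. Nguyen and A. A. Vogiatzi, Quadratic convexity for closed and free boundary high codimension mean curvature flow, arXiv:2611.24246.

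\bibitem{NW} L. Ni and B. Wu, Complete manifolds with nonnegative curvature operator, Proc. Amer. Math. Soc. 135 (2007), 3021--3028.

\bibitem{Pe} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem{SY} R. Schoen and S.-T. Yau, Conformally flat manifolds, Kleinian groups and scalar curvature, Invent. Math. 92 (1988), 47--71.

\bibitem{SX} K. Shiohama and H. W. Xu, The topological sphere theorem for complete submanifolds, Compositio Math. 107 (1997), 221--232.

\bibitem{Sm} S. Smale, On the structure of 5-manifolds, Ann. of Math. 75 (1962), 38--46.

\bibitem{St} D. Stowe, An Ahlfors derivative for conformal immersions, J. Geom. Anal. 25 (2015), 592--615.

\bibitem{Xi} Y. L. Xin, An application of integral currents to the vanishing theorems, Sci. Sinica Ser. A 27 (1984), 233--241.

\bibitem{XG} H. W. Xu and J. R. Gu, An optimal differentiable sphere theorem for complete manifolds, Math. Res. Lett. 17 (2010), 1111--1124.

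\end{thebibliography}

\end{document}
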